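\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=3cm,right=3cm,top=3.5cm,bottom=3.5cm]{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Non-uniqueness in law of SDEs and its threshold]{Non-uniqueness in law of fractional SDEs with divergence-free drift and its sharp threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

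\begin{abstract}
We study SDEs in dimension $d\geq2$ with a divergence-free drift in $L^q_tL^p_x$ and an additive fractional Brownian motion of Hurst index $H$, Brownian motion included. We develop a Lagrangian form of stochastic convex integration. If $Hd/p+(1-H)/q>1-H$, it produces one drift for which, from every starting point, the probabilistically strong solutions approximate the noise plus any bounded adapted control. If $q<1/(1-H)$, a construction up to a stopping time again gives non-uniqueness in law from every starting point. Conversely, let $H\leq1/2$ and $p>1/(1-H)$. If both inequalities are strictly reversed, we prove that from almost every starting point there is exactly one law of a weak solution, with no a priori condition on the solution. Thus the threshold for almost everywhere well-posedness lies beyond the one predicted by scaling. For Brownian noise it is given by $q>2$ and $d/p+1/q<1$, up to endpoints.
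\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A random forcing can make an ill-posed ordinary differential equation well-posed. The basic model is
\begin{equation}\label{sde}
dX_t=b(t,X_t)\,dt+dB_t,\qquad X_0=x\in\R^d,\qquad t\in[0,1],
\end{equation}
where $B$ is a fractional Brownian motion of Hurst index $H\in(0,1)$ and $b\in L^q_tL^p_x$. Scaling suggests that the noise prevails over the drift when
\begin{equation}\label{scaling}
\frac{Hd}{p}+\frac1q<1-H.
\end{equation}
For $H=1/2$ this is the strict Ladyzhenskaya--Prodi--Serrin condition, under which Krylov and R\"ockner \cite{KR} proved well-posedness.

Weak solutions exist well beyond \eqref{scaling}, see Krylov \cite{Kry} and Butkovsky and Gallay \cite{BG}. In \cite{Kry}, their uniqueness in law was posed as an open problem. It is now known that uniqueness can fail when the process starts at a singular point of the drift \cite{Zha,GG,Kry2}. However, for an incompressible flow the relevant question concerns typical particles:

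\smallskip
\emph{For which $p,q$ does uniqueness in law hold from almost every $x$, for all divergence-free $b\in L^q_tL^p_x$?}
\smallskip

\noindent For Brownian noise this question was taken up by L\"u, R\"ockner and Zhu \cite{LRZ}. The best negative result is due to L\"u and R\"ockner \cite{LR}. If $d/p+1/q>1$, they obtain two weak solutions from each point in a set of positive measure. The positive results for supercritical Lebesgue drifts give uniqueness only among limits of approximations or within restricted classes of solutions \cite{ZZ,HZ,GP}. The region between the lines $d/p+2/q=1$ and $d/p+1/q=1$ was left open. For $H\neq1/2$ we know of no answer to the question in any part of the supercritical range.

\bigskip

In this paper we answer the question, up to endpoints, for all $H\in[1/d,1/2]$. For smaller $H$ we answer it when $p>1/(1-H)$. The negative half of the answer holds for every $H\in(0,1)$ and every starting point.

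Our constructions rest on an idea which Hofmanov\'a, Zhu and Zhu \cite{HZZ} introduced for the stochastic Navier--Stokes equations. If each step of a convex integration scheme uses only the past of the noise, then its limit is a probabilistically strong solution, and enough freedom remains to change its law. Earlier applications of convex integration to \eqref{sde} work with the Fokker--Planck equation. They lose adaptedness and are unavailable for $H\neq1/2$. We run the adapted iteration on the trajectory itself. The new constraint is that the drift has to be deterministic, so only the particle may react to the noise. We therefore let the drift contain many small blobs moving in different directions, and let the particle choose which one to enter.

\subsection{Main results}
Throughout, $d\geq2$ and $p,q\in[1,\infty]$. The notions of solution are recalled in Section~\ref{s:not}.

\subsubsection{Drifts concentrated in space}
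The first result needs very little from the noise. By a \emph{noise of order $H$} we mean a continuous adapted process $Z$ with $Z_0=0$ and $\E|Z_t-Z_s|^2\leq C|t-s|^{2H}$ for some constant $C$.

\begin{thm}\label{thm:1}
Let $H\in(0,1)$ and suppose that
\begin{equation}\label{cond:1}
\frac{Hd}{p}+\frac{1-H}{q}>1-H.
\end{equation}
There is a divergence-free $b\in L^q_tL^p_x$, smooth in space for almost every time, with the following property. Let $x\in\R^d$ and $\eta>0$. On any stochastic basis, let $Z$ be a noise of order $H$ and let $\beta$ be a bounded progressively measurable process. Then there is a continuous adapted process $X$ such that $\E\int_0^1|b(t,X_t)|\,dt<\infty$,
\[
X_t=x+\int_0^tb(s,X_s)\,ds+Z_t,\qquad\text{and}\qquad
\E\sup_{t\leq1}\Big|X_t-x-\int_0^t\beta_s\,ds-Z_t\Big|\leq\eta.
\]
In particular, from every $x$ the equation \eqref{sde} has infinitely many probabilistically strong solutions with distinct laws.
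\end{thm}

For $H=1/2$, condition \eqref{cond:1} is the one in \cite{LR}. Even in this case the conclusion is stronger in three respects: it holds from every point, the solutions are strong, and they approximate any prescribed dynamics.

\subsubsection{Drifts concentrated in time}
A second obstruction does not depend on $p$.

\begin{thm}\label{thm:2}
Let $H\in(0,1)$ and $q<1/(1-H)$. There is a compactly supported divergence-free $b\in L^q_tL^\infty_x$, smooth away from $t=1/2$, such that from every $x\in\R^d$ the equation \eqref{sde} has two probabilistically strong solutions with distinct laws.
\end{thm}

\subsubsection{Sharpness}
The next theorem shows that these two obstructions determine the threshold.

\begin{thm}\label{thm:3}
Let $H\in(0,1/2]$ and suppose that
\begin{equation}\label{cond:3}
\frac{Hd}{p}+\frac{1-H}{q}<1-H,\qquad \min(p,q)>\frac1{1-H}.
\end{equation}
Let $b\in L^q_tL^p_x$ be divergence-free. Then for almost every $x\in\R^d$ the equation \eqref{sde} has a weak solution, and all weak solutions have the same law. This law is equivalent to the law of $x+B$.
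\end{thm}

If $H\geq1/d$, the first inequality in \eqref{cond:3} already implies $p>1/(1-H)$. The three theorems therefore combine as follows.

\begin{cor}\label{cor:1}
Let $H\leq1/2$, and assume that $H\geq1/d$ or $p>1/(1-H)$. Suppose that equality holds in neither of the conditions
\begin{equation}\label{threshold}
\frac{Hd}{p}+\frac{1-H}{q}<1-H,\qquad q>\frac1{1-H}.
\end{equation}
Then uniqueness in law holds from almost every point, for all divergence-free $b\in L^q_tL^p_x$, if and only if both conditions are satisfied. If one of them fails, then for some such $b$ uniqueness in law fails from every point.
\end{cor}

For Brownian noise we obtain a statement about the Fokker--Planck equation. By \cite{LR}, it is false when $d/p+1/q>1$.

\begin{cor}\label{cor:2}
Let $q>2$ and $d/p+1/q<1$, and let $b\in L^q_tL^p_x$ be divergence-free. For each absolutely continuous probability measure $\rho_0$, there is exactly one narrowly continuous curve of probability measures starting from $\rho_0$ that satisfies $\int_0^1\!\int|b|\,d\rho_t\,dt<\infty$ and $\partial_t\rho+\mathrm{div}(b\rho)=\frac12\Delta\rho$, provided that $\rho_0$ has a bounded density. For a general absolutely continuous $\rho_0$ there is at most one.
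\end{cor}

\begin{rem}
The exponent in \eqref{cond:1} has a simple origin. A blob of radius $\eps$ that travels a unit distance in time $\tau$ has norm of order $\eps^{d/p}\tau^{1/q-1}$. The correction needed to keep the particle inside it has total variation of order $\tau\eps^{1-1/H}$. Both can be made small exactly when \eqref{cond:1} holds.
\end{rem}

\begin{rem}
We do not decide the cases of equality in \eqref{threshold}. Theorem~\ref{thm:3} also says nothing about $H>1/2$ or $p\leq1/(1-H)$, and it does not address pathwise uniqueness.
\end{rem}

\subsection{Further relevant literature}
For uniqueness with fractional noise under subcritical assumptions, see \cite{NO,Le,GG}. The first inequality in \eqref{cond:3} is the existence condition of \cite{BG}. Critical Brownian equations are treated in \cite{RZ,LZ}. Equations that are unique in law but not pathwise are constructed in \cite{HR,LZ}. The results of \cite{LR} are extended to distribution-dependent equations in \cite{Lu}. Galeati \cite{Gal} proved almost everywhere pathwise uniqueness when $b$ is a Leray solution, using regularity that comes from the Navier--Stokes equations.

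On the two-dimensional torus, Moerschell and Sorella \cite{MSo} found drifts in $L^q_tL^\infty_x$, $q<2$, with non-unique parabolic solutions of the advection--diffusion equation. This is the closest earlier result to Theorem~\ref{thm:2}.

Several of our tools have earlier sources. Concentrated travelling blobs appear in \cite{MSa}. The geometry in Section~\ref{s:II} is a variant of the Cantor-type flow of Kumar \cite{Kum}, see also \cite{BCK}. Iterative bounds in expectation were used for stochastic convex integration in \cite{CDZ}. Lemma~\ref{lem:freeze} iterates the freezing argument of \cite{FP,DR} and is related to the occupation estimates in \cite{BG}. Finally, Corollary~\ref{cor:1} parallels the theory of ODEs with Sobolev fields, where almost everywhere uniqueness holds in $L^1_tW^{1,p}_x$ for $p>d$ \cite{CC} and fails for $p<d$ \cite{BCDL}. As in \cite{CC}, our uniqueness proof estimates an arbitrary solution by quantities evaluated along a regular one.

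\subsection{Organization of the paper}
Section~\ref{s:not} fixes the notation. Section~\ref{s:I} contains the convex integration scheme and proves Theorem~\ref{thm:1}. Theorem~\ref{thm:2} is proved in Section~\ref{s:II}, and Theorem~\ref{thm:3} and Corollary~\ref{cor:2} in Section~\ref{s:III}. The building blocks are described in Appendix~\ref{s:A}.

\section{Notations}\label{s:not}

\subsection{Function spaces}
We write $L^q_tL^p_x=L^q([0,1];L^p(\R^d))$ and denote its norm by $\|\cdot\|_{q,p}$. Drifts are Borel functions, and the divergence is taken in the sense of distributions. The letter $C$ denotes a constant that may change from line to line. The centered Gaussian density on $\R^d$ with covariance $\sigma^2\mathrm{Id}$ is denoted by $G_\sigma$. We set
\[
\gamma:=\frac{1}{1-H}.
\]

\subsection{Probabilistic elements}
All stochastic bases $(\Omega,\cF,(\cF_t),\bP)$ satisfy the usual conditions. An $(\cF_t)$-fractional Brownian motion is a process $B_t=\int_0^tK_H(t,s)\,dW_s$, where $W$ is a $d$-dimensional $(\cF_t)$-Brownian motion and $K_H$ is the standard Volterra kernel \cite{DU,NO}. It is a noise of order $H$.

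\begin{defn}
A \emph{weak solution} of \eqref{sde} consists of a stochastic basis, an $(\cF_t)$-fractional Brownian motion $B$ and a continuous adapted process $X$ such that, almost surely, $\int_0^1|b(t,X_t)|\,dt<\infty$ and \eqref{sde} holds in integral form. It is \emph{probabilistically strong} if $X$ is adapted to the normal filtration of $B$.
\end{defn}

We recall two standard facts for $H\leq1/2$. First, for $s<t$ the conditional law of $B_t$ given $\cF_s$ is Gaussian. Its mean is $m_{s,t}=\int_0^sK_H(t,r)\,dW_r$, and its covariance $\sigma(s,t)^2\mathrm{Id}$ is deterministic. By local nondeterminism \cite{Pit},
\begin{equation}\label{lnd}
c\,(t-s)^H\leq\sigma(s,t)\leq(t-s)^H.
\end{equation}

Second, by \cite{DU,NO} we have $\int_0^t\beta_s\,ds=\int_0^tK_H(t,s)(\mathcal T\beta)_s\,ds$, where $\mathcal T$ is the identity for $H=1/2$ and otherwise
\[
(\mathcal T\beta)_s=c_H\,s^{H-\frac12}\int_0^s(s-r)^{-\frac12-H}r^{\frac12-H}\beta_r\,dr.
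\]
Since $r\leq s$ in this integral, the Hardy--Littlewood--Sobolev inequality gives
\begin{equation}\label{hls}
\|\mathcal T\beta\|_{L^2(0,1)}\leq C\|\beta\|_{L^\gamma(0,1)}.
\end{equation}
Now let $\beta$ be progressively measurable with $\int_0^1|\beta_t|^\gamma dt\leq L$, and put $v=\mathcal T\beta$. By Girsanov's theorem, $B+\int_0^\cdot\beta_s\,ds$ is an $(\cF_t)$-fractional Brownian motion under
\begin{equation}\label{gir}
\tilde\bP=\exp\Big(-\int_0^1v\,dW-\frac12\int_0^1|v|^2dt\Big)\bP.
\end{equation}
By \eqref{hls} and the Cauchy--Schwarz inequality,
\begin{equation}\label{gir2}
\bP(\Gamma)\leq C_L\,\tilde\bP(\Gamma)^{1/2}\qquad\text{for all }\Gamma\in\cF.
\end{equation}

\section{Non-uniqueness in law I: drifts concentrated in space}\label{s:I}

In this section \eqref{cond:1} is assumed. Given a divergence-free $v\in C_c^\infty((0,1)\times\R^d)$, we consider the relaxed equation
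\begin{equation}\label{relaxed}
X_t=x+Z_t+\int_0^t\big(v(s,X_s)+R_s\big)\,ds.
\end{equation}
Here $X$ is adapted, and the defect $R$ is progressively measurable. The defect plays the role of the Reynolds stress. Along the iteration we propagate the bound
\begin{equation}\label{ind}
\sup_{s\neq t}\frac{\E|Z_t-Z_s|^2}{|t-s|^{2H}}+\sup_{t\leq1}\E|X_t|^2+\E\int_0^1|R_t|^2dt\leq M.
\end{equation}
The essential point of the next proposition is that the perturbation $w$ is chosen before the solution.

\begin{prp}[Main iteration]\label{prp:it}
Let $v$ be as above, $M\geq1$ and $\eta\in(0,1)$. There exist $M'\geq M$ and a divergence-free $w\in C_c^\infty((0,1)\times\R^d)$ with the following properties. We have $\|w\|_{q,p}\leq\eta$, and $w$ vanishes outside a set of times of measure at most $\eta$. Moreover, let $(X,R)$ solve \eqref{relaxed} and satisfy \eqref{ind}, for some $x$ and $Z$ on some stochastic basis. Then there is an adapted solution $(X',R')$ of \eqref{relaxed} with drift $v+w$ and the same $x$ and $Z$, which satisfies \eqref{ind} with $M'$ and
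\begin{equation}\label{itest}
\E\sup_{t\leq1}|X'_t-X_t|\leq\eta,\qquad
\E\int_0^1|R'_t|\,dt\leq\eta,\qquad
\E\int_0^1|w(t,X'_t)|\,dt\leq\E\int_0^1|R_t|\,dt+\eta.
\end{equation}
\end{prp}

We postpone its proof to Section~\ref{s:it} and first deduce the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:1}]
Set $v_0=0$ and $M_0=1$. Given $v_n=w_1+\dots+w_n$ and $M_n$, apply Proposition~\ref{prp:it} with
\[
\eta_{n+1}=2^{-n-1}\Big(1+\sum_{k\leq n}\|\nabla w_k\|_\infty\Big)^{-1}.
\]
Denote the resulting field by $w_{n+1}$, and put $M_{n+1}=M'+1+2\|v_{n+1}\|_\infty^2$. In particular, $M_n\geq n+2\|v_n\|_\infty^2$. Define $b=\sum_nw_n$ where the series converges absolutely, and $b=0$ elsewhere. The series converges in $L^q_tL^p_x$, so $b$ is divergence-free. By the Borel--Cantelli lemma, for almost every $t$ only finitely many $w_n(t,\cdot)$ are nonzero.

Now let $x,Z,\beta,\eta$ be given. For $n_0$ to be chosen, set
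\[
X^{n_0}_t=x+Z_t+\int_0^t\beta_s\,ds,\qquad R^{n_0}_t=\beta_t-v_{n_0}(t,X^{n_0}_t).
\]
This pair solves \eqref{relaxed} with drift $v_{n_0}$. The left side of \eqref{ind} is at most $C(x,Z,\beta)+2\|v_{n_0}\|_\infty^2$. Hence we can fix $n_0$ such that \eqref{ind} holds with $M_{n_0}$ and $2^{-n_0}\leq\eta$.

Proposition~\ref{prp:it} now yields adapted pairs $(X^n,R^n)$ for all $n>n_0$. By \eqref{itest}, $X^n$ converges in $L^1(\Omega;C([0,1];\R^d))$ to an adapted process $X$, and
\[
\E\sup_{t\leq1}|X_t-X^n_t|\leq\sum_{k>n}\eta_k\leq2^{-n}\Big(1+\sum_{k\leq n}\|\nabla w_k\|_\infty\Big)^{-1},\qquad n\geq n_0.
\]
For $n=n_0$ this is the required approximation. It also gives
\begin{equation}\label{lim}
\E\int_0^1|w_n(t,X_t)-w_n(t,X^n_t)|\,dt\leq2^{-n},\qquad
\E\int_0^1|v_n(t,X_t)-v_n(t,X^n_t)|\,dt\leq2^{-n}.
\end{equation}
By \eqref{itest}, $\E\int_0^1|w_n(t,X^n_t)|\,dt\leq\eta_{n-1}+\eta_n$ for $n\geq n_0+2$. Together with \eqref{lim}, this shows that $\E\int_0^1\sum_n|w_n(t,X_t)|\,dt<\infty$. Consequently $v_n(\cdot,X)$, and hence also $v_n(\cdot,X^n)$, converges to $b(\cdot,X)$ in $L^1(\Omega\times[0,1])$. Since $R^n\to0$ in the same space, we may pass to the limit in \eqref{relaxed}.

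For the last assertion, take $Z=B$ with its normal filtration, $\eta=1/3$ and $\beta\equiv ke_1$, $k\in\mathbb N$. Then $|\E X_1-x-ke_1|\leq1/3$, so different $k$ give different laws.
\end{proof}

\subsection{The main iteration -- proof of Proposition~\ref{prp:it}}\label{s:it}

\subsubsection{Choice of parameters}
By \eqref{cond:1} we can fix $\kappa>0$ such that
\begin{equation}\label{kappa}
\frac dp>\Big(1-\frac1q\Big)\Big(\frac{(1+\kappa)(1-H)}{H}+\kappa\Big).
\end{equation}
We shall choose, in this order, a large integer $N$, a small $\ell>0$ and a small $\eps>0$. The mollification time $\theta$ and the travel time $\tau$ are
\[
\theta=\eps^{(1+\kappa)/H},\qquad\tau=\eps^\kappa\theta^{1-H},
\]
so that
\begin{equation}\label{par}
\theta^{2H}\eps^{-2}=\eps^{2\kappa},\qquad\tau\theta^{H-1}=\eps^\kappa.
\end{equation}
Below, $C$ does not depend on $N,\ell,\eps,M$ or $v$. We write $o(1)$ for a quantity that tends to zero with $\eps$ when $N,\ell,M,v$ are fixed, uniformly over all solutions satisfying \eqref{ind}.

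Let $\mathcal P\subset\R^d\times\R^d$ be the finite set given by Lemma~\ref{lem:net} for this $\ell$. We take $\eps$ so small that $3\tau<1/N$ and
\begin{equation}\label{sep}
|y+sz-y'-sz'|\geq5\eps\qquad\text{for all }s\in[0,1]\text{ and all }(y,z)\neq(y',z')\text{ in }\mathcal P.
\end{equation}

\subsubsection{Construction of $w$}
Fix a smooth nondecreasing function $\chi$ with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. Fix also $\psi\in C_c^\infty((0,3))$ with $\psi=1$ on $[1,2]$. Let $t_j=j/N$, and for $j=1,\dots,N-1$ put
\[
\chi_j(t)=\chi\Big(\frac{t-t_j}{\tau}\Big),\qquad\psi_j(t)=\psi\Big(\frac{t-t_j}{\tau}\Big).
\]
With the fields $\Psi_z$ of Lemma~\ref{lem:blob}, define
\[
w(t,u)=\sum_{j=1}^{N-1}\dot\chi_j(t)\sum_{(y,z)\in\mathcal P}\Psi_z\Big(\frac{u-y-\chi_j(t)z}{\eps}\Big).
\]
Thus, shortly after each time $t_j$, a blob moves from $y$ to $y+z$ for every $(y,z)\in\mathcal P$. The field $w$ is smooth, compactly supported and divergence-free. Its time support has measure at most $N\tau=o(1)$. By \eqref{kappa},
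\[
\|w\|_{q,p}\leq C_{N,\ell}\,\eps^{d/p}\tau^{1/q-1}=o(1).
\]

\subsubsection{Mollification}
Extend $Z$ by zero to negative times and set $Z^\theta_t=\theta^{-1}\int_{t-\theta}^tZ_s\,ds$. The average only involves the past, so $Z^\theta$ is adapted. By \eqref{ind},
\begin{equation}\label{moll}
\E|Z_t-Z^\theta_t|^2\leq M\theta^{2H},\qquad\E|\dot Z^\theta_t|^2\leq M\theta^{2H-2}.
\end{equation}

\subsubsection{Construction of $X'$}
We first replace the defect by fast displacements with a delay. Let $\rho_j=\int_{t_{j-1}}^{t_j}R_s\,ds$ and
\[
\hat X_t=x+Z_t+\int_0^tv(s,X_s)\,ds+\sum_j\chi_j(t)\rho_j,\qquad S=\hat X-Z+Z^\theta.
\]
Both processes are adapted, and $S$ is absolutely continuous. At any time, $|\hat X-X|$ is bounded by the integral of $|R|$ over at most two consecutive intervals of the grid. Hence
\begin{equation}\label{hat}
\E\sup_{t\leq1}|\hat X_t-X_t|\leq(2M/N)^{1/2}.
\end{equation}

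Next the particle selects a blob. Let $(y_j,z_j)$ be the element of $\mathcal P$ nearest to $(S_{t_j},\rho_j)$, with ties broken by a fixed ordering. It is $\cF_{t_j}$-measurable. Denote the distance between the two pairs by $e_j$. Since $S_{t_j}=X_{t_j}-\rho_j-(Z_{t_j}-Z^\theta_{t_j})$, we have $\E|(S_{t_j},\rho_j)|^2\leq CM$. Lemma~\ref{lem:net} then gives
\begin{equation}\label{ej}
\E e_j\leq CM\ell.
\end{equation}
We define
\[
X'=\hat X+\Gamma,\qquad\Gamma_t=\sum_j\psi_j(t)\big(y_j+\chi_j(t)z_j-S_t\big).
\]
As $\psi_j$ vanishes up to time $t_j$, the process $X'$ is adapted. On the support of $\dot\chi_j$ we have $\psi_j=1$, and therefore
\[
X'_t=y_j+\chi_j(t)z_j+Z_t-Z^\theta_t.
\]
If in addition $|Z_t-Z^\theta_t|\leq\eps$, then \eqref{sep} and Lemma~\ref{lem:blob} give $w(t,X'_t)=\dot\chi_j(t)z_j$. Otherwise these two vectors differ by at most $C_\ell\dot\chi_j(t)$. By Chebyshev's inequality, \eqref{moll} and \eqref{par},
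\begin{equation}\label{ride}
\E\int_0^1\Big|w(t,X'_t)-\sum_j\dot\chi_j(t)z_j\Big|\,dt\leq C_\ell NM\eps^{2\kappa}=o(1).
\end{equation}

\subsubsection{Definition of the defect $R'$}
The pair $(X',R')$ solves \eqref{relaxed} with drift $v+w$ if we set
\begin{equation}\label{Rnew}
R'=\big[v(\cdot,X)-v(\cdot,X')\big]+\sum_j\dot\chi_j(\rho_j-z_j)+\Big[\sum_j\dot\chi_jz_j-w(\cdot,X')\Big]+\dot\Gamma.
\end{equation}

\subsubsection{Verification of the inductive estimates}
For $t\in[t_j,t_j+3\tau]$,
\[
y_j+\chi_j(t)z_j-S_t=(y_j-S_{t_j})+\chi_j(t)(z_j-\rho_j)-\int_{t_j}^t\big(\dot Z^\theta_s+v(s,X_s)\big)\,ds.
\]
The supremum and the total variation of this expression are at most $2e_j+\omega_j$, where
\[
\omega_j=\int_{t_j}^{t_j+3\tau}\big(|\dot Z^\theta_s|+\|v\|_\infty\big)\,ds.
\]
By \eqref{moll} and \eqref{par}, $\E\omega_j=o(1)$. The total variation of $\psi_j$ is a fixed constant, so \eqref{ej} yields
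\begin{equation}\label{Gam}
\E\sup_{t\leq1}|\Gamma_t|+\E\int_0^1|\dot\Gamma_t|\,dt\leq CMN\ell+o(1).
\end{equation}
Combining \eqref{hat}--\eqref{Gam} with $|z_j|\leq|\rho_j|+e_j$, we obtain
\begin{align*}
\E\sup_{t\leq1}|X'_t-X_t|&\leq(2M/N)^{1/2}+CMN\ell+o(1),\\
\E\int_0^1|R'_t|\,dt&\leq\|\nabla v\|_\infty\,\E\sup_{t\leq1}|X'_t-X_t|+CMN\ell+o(1),\\
\E\int_0^1|w(t,X'_t)|\,dt&\leq\E\int_0^1|R_t|\,dt+CMN\ell+o(1).
\end{align*}
Choosing $N$ large, then $\ell$ small and then $\eps$ small, we get \eqref{itest} and the stated properties of $w$.

Finally, the parameters are now fixed, so $v,w,y_j,z_j$ are bounded by deterministic constants. The second moments of $\hat X_t$, $S_t$, $\dot S_t$ and $\rho_j$ are bounded, uniformly in $t$, in terms of $M$, $v$ and the parameters. The formulas for $X'$ and $R'$ therefore give \eqref{ind} with a constant $M'$ that does not depend on the solution. This completes the proof of Proposition~\ref{prp:it}.\qed

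\section{Non-uniqueness in law II: drifts concentrated in time}\label{s:II}

Here $q<\gamma$. In this regime the blobs can move so quickly that the noise never pushes the particle out of them, at least up to a positive stopping time. We build two interlaced families of blobs, either of which can pick up the particle.

\subsection{Construction of the drift}

\subsubsection{Choice of parameters}
Fix $\alpha\in(1-1/q,H)$ and $c=1/(10\sqrt d)$. Choose an odd integer $\lambda\geq3$ so large that
\begin{equation}\label{lam}
\lambda^{-1}(\lambda/c)^{(1-1/q)/\alpha}<1.
\end{equation}
For $n\geq0$ put
\[
c_n=c^{n+1},\qquad r_n=\tfrac15c_n\lambda^{-n-1},\qquad T_n=\tfrac12(c/\lambda)^{n/\alpha}.
\]
Note that $T_{n+1}\leq T_n/2$.

Let $Q^0=[-\frac12,\frac12)^d$ and $Q^1=[-1,1)^d$. For $i\in\{0,1\}$ define
\[
\Lambda^i_n=Q^i\cap\lambda^{-n}\big(\mathbb Z^d+i(\tfrac12,\dots,\tfrac12)\big).
\]
The cells $y+\lambda^{-n}[-\frac12,\frac12)^d$, $y\in\Lambda^i_n$, tile $Q^i$. Since $\lambda$ is odd, these tilings are nested. Hence each $y\in\Lambda^i_{n+1}$ has a parent $y^*\in\Lambda^i_n$, and every coordinate of $y-y^*$ is at most $(\lambda^{-n}-\lambda^{-n-1})/2$ in absolute value.

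\subsubsection{Motion of the blobs}
For $y\in\Lambda^0_{n+1}\cup\Lambda^1_{n+1}$ and $t\in[T_{n+1},T_n]$, let
\[
\xi_y(t)=y^*+\mathrm{diag}\big(\mu_n(t),\nu_n(t),\dots,\nu_n(t)\big)(y-y^*).
\]
The smooth functions $\mu_n$ and $\nu_n$ decrease from $1$ to $c_n$. Their derivatives are bounded by $C/T_n$ and are supported in the interior of the first and of the second half of $[T_{n+1},T_n]$, respectively.

Any two of these curves stay at distance at least $5r_n=c_n\lambda^{-n-1}$. Indeed:
\begin{itemize}
\item If they belong to the same family and have the same parent, their initial distance is at least $\lambda^{-n-1}$, and no coordinate is contracted by more than the factor $c_n$.
\item If they belong to the same family and have different parents, some coordinate differs by at least $\lambda^{-n-1}$ at all times.
\item If they belong to different families, their second coordinates differ by at least $\lambda^{-n-1}/2$ during the first half of the interval. Their first coordinates differ by at least $(\frac12-c_n)\lambda^{-n}$ during the second half.
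\end{itemize}

We set $b(t,\cdot)=0$ for $t\leq1/2$ and
\[
b(\tfrac12+t,u)=\sum_{y\in\Lambda^0_{n+1}\cup\Lambda^1_{n+1}}\Psi_{\dot\xi_y(t)}\Big(\frac{u-\xi_y(t)}{r_n}\Big),\qquad t\in[T_{n+1},T_n].
\]
The summands have disjoint supports contained in $[-1,1]^d$. The field $b$ is divergence-free and smooth away from $t=1/2$. For $t\in[T_{n+1},T_n]$,
\begin{equation}\label{core}
b(\tfrac12+t,u)=\dot\xi_y(t)\qquad\text{whenever }|u-\xi_y(t)|\leq r_n.
\end{equation}
The $n$-th time interval contributes at most $C\lambda^{-n}T_n^{1/q-1}$ to $\|b\|_{q,\infty}$. These numbers are summable by \eqref{lam}.

\subsection{Construction of the solutions}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
For $a\in Q^i$, let $y_n\in\Lambda^i_n$ be the center of the cell containing $a$, and put $o_n=\sum_{k\geq n}c_k(y_{k+1}-y_k)$. Then $|o_n|\leq\sqrt d\,c_n\lambda^{-n}$, which gives $|o_{n+1}|\leq r_n/2$. Define
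\[
g^i_a(0)=a,\qquad g^i_a(t)=\xi_{y_{n+1}}(t)+o_{n+1}\quad\text{for }t\in[T_{n+1},T_n].
\]
At $t=T_n$ both adjacent formulas give $y_n+o_n$. The $n$-th piece has length at most $C\lambda^{-n}$. Thus $g^i_a$ is absolutely continuous on $[0,1/2]$, and it depends measurably on $a$.

Let $L=r_0/(2T_0^\alpha)$, so that $LT_n^\alpha=r_n/2$, and set
\[
\mathfrak t=\inf\big\{t>0:|B_{1/2+t}-B_{1/2}|>Lt^\alpha\big\}\wedge\tfrac12.
\]
Then $1/2+\mathfrak t$ is a stopping time. The paths of $B$ are H\"older continuous with an exponent larger than $\alpha$, so $\mathfrak t>0$ almost surely.

Up to time $1/2$ we let $X=x+B$, and we write $a=x+B_{1/2}$. If $a\in Q^i$, we can continue by
\begin{equation}\label{chain}
X_{1/2+t}=g^i_a(t)+B_{1/2+t}-B_{1/2},\qquad0\leq t\leq\mathfrak t.
\end{equation}
For $t\in[T_{n+1},T_n]$ this point is within distance $r_n$ of $\xi_{y_{n+1}}(t)$. By \eqref{core}, the process \eqref{chain} therefore solves \eqref{sde}. If $a\notin[-1,1]^d$, we continue by $X=x+B$ until this process hits $[-1,1]^d$. Almost surely one of these cases occurs, and we obtain an adapted solution up to a stopping time strictly larger than $1/2$.

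For every $\delta>0$, the drift is bounded and Lipschitz on $[1/2+\delta,1]\times\R^d$. So the equation has a unique pathwise solution after the stopping time, and this extends $X$ to an adapted solution on $[0,1]$.

Let $X^1$ be the solution that uses $i=1$ whenever $a\in Q^1$. Let $X^0$ use $i=0$ for $a\in Q^0$, and $i=1$ for $a\in Q^1\setminus Q^0$. If $a\in Q^0$, $n\geq1$ and $T_n\leq\mathfrak t$, then
\[
\dist\big(X^i_{1/2+T_n},\Lambda^i_n\big)\leq|o_n|+r_n/2\leq r_{n-1}<\lambda^{-n}/4.
\]
On the other hand, $\dist(\Lambda^0_n,\Lambda^1_n)\geq\lambda^{-n}/2$. Consider the Borel set of paths
\[
\big\{\omega:\ \omega_{1/2}\in Q^0,\ \ \dist(\omega_{1/2+T_n},\Lambda^0_n)<\lambda^{-n}/4\text{ for all large }n\big\}.
\]
It has probability $\bP(x+B_{1/2}\in Q^0)>0$ under the law of $X^0$, and probability zero under the law of $X^1$.
\end{proof}

\section{Uniqueness in law below the threshold}\label{s:III}

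From now on $H\leq1/2$ and \eqref{cond:3} holds. Girsanov's theorem identifies the law of a solution as long as its energy $\int_0^t|b(s,X_s)|^\gamma ds$ is finite. The difficulty is that the energy may jump from a finite value to infinity. The next proposition rules this out. It makes no assumption on the divergence.

We call $X$ an \emph{$f$-process from $x$} if, on some stochastic basis,
\[
X_t=x+\int_0^t\beta_s\,ds+B_t,\qquad\int_0^1|\beta_t|\,dt<\infty,\qquad|\beta_t|\leq f(t,X_t),
\]
where $\beta$ is progressively measurable and $B$ is an $(\cF_t)$-fractional Brownian motion. If $\beta$ is set to zero after a stopping time, the result is again an $f$-process.

\begin{prp}\label{prp:cont}
Let $p,q<\infty$, and let $0\leq f\in L^q_tL^p_x$ have bounded support. There is a Lebesgue null set $\mathcal N\subset\R^d$ with the following property. For every $x\notin\mathcal N$ and every $f$-process from $x$, the map $t\mapsto\int_0^t|\beta_s|^\gamma ds$ is almost surely continuous from $[0,1]$ to $[0,\infty]$.
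\end{prp}

The proof occupies Sections~\ref{s:stab} and~\ref{s:cont}. We first use the proposition to prove the theorem.

\subsection{Proof of Theorem~\ref{thm:3}}
For a path $\omega$ write $\cE_t(\omega)=\int_0^t|b(s,\omega_s)|^\gamma ds$.

\emph{Step 1: existence.}
Fix a reference basis carrying $W$ and $B$. Let $U\subset\R^d$ be a ball, and let $\mathbf m=\1_U\,dx\otimes\bP$. Under $\mathbf m$, the variable $x+B_t$ has a density bounded by $1$ and of total mass $|U|$. Since $p,q>\gamma$, H\"older's inequality shows that $\cE_1(x+B)<\infty$ holds $\mathbf m$-almost everywhere. We may thus define
\[
v=\mathcal T\big(b(\cdot,x+B)\big),\qquad D_x=\exp\Big(\int_0^1v\,dW-\frac12\int_0^1|v|^2dt\Big).
\]
We claim that $\E D_x=1$ for almost every $x$.

Let $b_n$ be space-time mollifications of $b$, and define $v_n$ and $D^n_x$ accordingly. We have $b_n\to b$ in $L^\gamma_{\mathrm{loc}}$. By \eqref{hls}, $v_n\to v$ in $L^2(0,1)$ in $\mathbf m$-measure, and hence $D^n\to D$ in $\mathbf m$-measure.

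Since $b_n$ is bounded, $\E D^n_x=1$. Under $D^n_x\bP$, the process $W^n=W-\int_0^\cdot v_n\,ds$ is a Brownian motion, and $x+B$ solves \eqref{sde} with drift $b_n$ and the noise associated with $W^n$. The flow of this equation preserves Lebesgue measure for each realization of the noise. Therefore
\[
\int\!\!\int_0^1|b_n(t,x+B_t)|^\gamma dt\;D^n\,d\mathbf m\leq|U|^{1-\gamma/p}\|b\|_{q,p}^\gamma.
\]
By \eqref{hls}, the variables $\int_0^1|v_n|^2dt$ are tight under the measures $D^n\mathbf m$. The same is then true of $\log D^n=\int_0^1v_n\,dW^n+\frac12\int_0^1|v_n|^2dt$. Thus $\sup_n\int_{\{D^n>L\}}D^n\,d\mathbf m\to0$ as $L\to\infty$, that is, $(D^n)$ is uniformly integrable. It follows that $\int_U\E D_x\,dx=|U|$. As $\E D_x\leq1$, the claim is proved.

For such $x$, the process $x+B$ is a weak solution of \eqref{sde} under $D_x\bP$. Since $D_x>0$, its law is equivalent to that of $x+B$ under $\bP$.

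\emph{Step 2: continuity of the energy.}
The inequalities in \eqref{cond:3} are strict. Hence for each $k\in\mathbb N$, the function $f=|b|\1_{\{|u|\leq k\}}$ satisfies the assumptions of Proposition~\ref{prp:cont} with some finite exponents. A weak solution whose drift is switched off when it leaves the ball of radius $k$ is an $f$-process. Every continuous path stays in one of these balls. So, for $x$ outside a null set, $t\mapsto\cE_t(X)$ is almost surely continuous in $[0,\infty]$ for every weak solution $X$ from $x$.

\emph{Step 3: uniqueness.}
Let $x$ be outside the null sets of Steps 1 and 2, and let $X$ be any weak solution from $x$. Fix $L>0$ and put
\[
\tau=\inf\{t:\cE_t(X)\geq L\}\wedge1,\qquad\beta_t=b(t,X_t)\1_{\{t<\tau\}}.
\]
Let $\tilde\bP$ be given by \eqref{gir}. Under $\tilde\bP$, the process $\tilde X=x+\int_0^\cdot\beta_s\,ds+B$ is a fractional Brownian motion started at $x$. It agrees with $X$ on $[0,\tau]$.

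If $\cE_1(X)\geq L$, then Step 2 gives $\cE_\tau(\tilde X)=\cE_\tau(X)=L$. If $\cE_1(X)<L$, then $\tau=1$ and $\tilde X=X$. Consequently
\[
\{\cE_1(X)<L\}=\{\cE_1(\tilde X)<L\}.
\]
On this event, $d\bP/d\tilde\bP$ equals the functional $D_x$ evaluated at the $\tilde\bP$-Brownian motion $W+\int_0^\cdot\mathcal T\beta\,ds$. Hence, for every Borel set of paths $\Gamma$,
\[
\bP\big(X\in\Gamma,\ \cE_1(X)<L\big)=\E\big[D_x\1_{\{x+B\in\Gamma,\ \cE_1(x+B)<L\}}\big],
\]
where the right side is computed on the reference basis. Let $L\to\infty$. Taking for $\Gamma$ the whole path space gives $\bP(\cE_1(X)<\infty)=\E D_x=1$. Therefore $\bP(X\in\Gamma)=\E[D_x\1_{\{x+B\in\Gamma\}}]$ for every $\Gamma$.\qed

\begin{proof}[Proof of Corollary~\ref{cor:2}]
By the superposition principle \cite[Theorem 2.5]{Tre}, any curve as in the statement consists of the time marginals of a solution to the martingale problem for $\frac12\Delta+b\cdot\nabla$. Conditioning on the initial point gives, for $\rho_0$-almost every $x$, the law of a weak solution from $x$. By Theorem~\ref{thm:3} with $H=1/2$, these laws are uniquely determined, and hence so is the curve.

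For existence, let $\rho_0$ have a density bounded by $C_0$, and take the marginals of the solutions from Step 1 with initial law $\rho_0$. The corresponding marginals for $b_n$ have densities bounded by $C_0$. Since $D^n\to D$ in $L^1(\mathbf m)$ for every ball $U$, this bound passes to the limit. H\"older's inequality then gives the integrability of $b$, and It\^o's formula gives the equation.
\end{proof}

\subsection{A stability estimate}\label{s:stab}
Let $p,q<\infty$. We show that, for most starting points, an $f$-process has a drift of small total variation whenever $f$ is small in $L^1$. The estimate is uniform over all $f$-processes.

Fix $\eps\in(0,1]$ and put $h=\eps^{1/H}$ and $\vartheta=H+Hd/p$. By \eqref{cond:3}, $\vartheta<1$. Let $Q$ range over the cubes of the grid $\eps\mathbb Z^d$. For $g\geq0$ on $\R^d$ write
\[
g_{Q,a}=\Big(\eps^{-d}\int_Qg^a\,du\Big)^{1/a},\qquad[g]=\sup_Qg_{Q,p}.
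\]
For $\sigma\leq\eps$ and $k\in\{0,1\}$ we have $|\nabla^kG_\sigma(z)|\leq C\sigma^{-k-d}e^{-|z|/\sigma}e^{-|z|/\eps}$. H\"older's inequality on each cube therefore gives
\begin{equation}\label{heat}
|\nabla^k(G_\sigma*g)(y)|\leq C\sigma^{-k}(\eps/\sigma)^{d/a}\sum_Qe^{-\dist(y,Q)/\eps}g_{Q,a},\qquad a\in\{1,p\}.
\end{equation}
For $0<\delta\leq h$ define
\[
\mathcal M_{t,\delta}\,g(x)=
\begin{cases}
\E\sup_{|z|\leq\eps}(G_{\sigma(t-\delta,t)}*g)(x+z+m_{t-\delta,t}),&t>\delta,\\
\E\,g(x+B_t),&0<t\leq\delta.
\end{cases}
\]
This function does not depend on the stochastic basis. By \eqref{lnd} and \eqref{heat},
\begin{equation}\label{Mest}
\int_{\R^d}\mathcal M_{t,\delta}\,g(x)\,dx\leq C(h/\delta)^{Hd/a}\,\eps^d\sum_Qg_{Q,a},\qquad a\in\{1,p\}.
\end{equation}

\begin{lem}\label{lem:freeze}
Let $X_t=x+A_t+B_t$, where $A_t=\int_0^t\beta_s\,ds$ is adapted and $\int_0^1|\beta_s|\,ds\leq\eps$. Let $0\leq g\in L^p(\R^d)$ be Borel, $t\in(0,1]$ and $0<\delta\leq h$. Then
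\[
\E\,g(X_t)\leq\mathcal M_{t,\delta}\,g(x)+C\eps^{d/p}[g]\;\E\int_{(t-\delta)_+}^t(t-r)^{-\vartheta}|\beta_r|\,dr,
\]
provided that the last expectation is finite.
\end{lem}

\begin{proof}
By the Vitali--Carath\'eodory theorem, $g$ is a limit in $L^p$ of lower semicontinuous majorants. The right side is continuous in $g\in L^p$, so we may assume that $g$ is lower semicontinuous.

Let $s=(t-\delta)_+$, $s_j=t-2^{-j}(t-s)$ and $X^j=x+A_{s_j}+B_t$. We have $|A_s|\leq\eps$, and $A_s=0$ if $t\leq\delta$. Conditioning on $\cF_s$ thus gives $\E g(X^0)\leq\mathcal M_{t,\delta}\,g(x)$.

Next we condition on $\cF_{s_{j+1}}$. With $\sigma=\sigma(s_{j+1},t)\leq\eps$, we find
\[
\E g(X^{j+1})-\E g(X^j)\leq\|\nabla(G_\sigma*g)\|_\infty\,\E|A_{s_{j+1}}-A_{s_j}|
\leq C\eps^{d/p}[g]\;\E\int_{s_j}^{s_{j+1}}(t-r)^{-\vartheta}|\beta_r|\,dr.
\]
The second inequality uses \eqref{heat}, \eqref{lnd} and the fact that $t-r\leq2(t-s_{j+1})$ on the interval of integration. Since $X^j\to X_t$, the claim follows by summing over $j$ and applying Fatou's lemma.
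\end{proof}

\begin{prp}\label{prp:stab}
There is $\kappa>0$ such that the following holds. Let $0\leq f\in L^q_tL^p_x$ be supported in $[0,1]\times U$ for a ball $U$, and let $\eps\in(0,1]$. Then there is a function $\Phi\geq0$ on $\R^d$ with
\begin{equation}\label{Phi}
\int_{\R^d}\Phi\,dx\leq C_U\big(\|f\|_{1,1}+\eps^{1+\kappa}\|f\|_{q,p}^q\big)
\end{equation}
such that, for every $x$, every $f$-process from $x$ satisfies
\[
\bP\Big(\int_0^1|\beta_t|\,dt\geq\eps\Big)\leq\frac{\Phi(x)}{\eps}.
\]
\end{prp}

\begin{proof}
Switch off $\beta$ when $\int_0^t|\beta_s|\,ds$ reaches $\eps$. By Markov's inequality, it is then enough to prove $\E\int_0^1|\beta_t|\,dt\leq\Phi(x)$ under the assumption $\int_0^1|\beta_t|\,dt\leq\eps$.

\emph{Decomposition of $f$.}
Put $\nu=Hd/(p(q-1))$. The first inequality in \eqref{cond:3} is equivalent to
\begin{equation}\label{nu}
\nu<1-\vartheta.
\end{equation}
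Let $\Lambda=c_0h^{H-1}$, with $c_0>0$ to be chosen. Set $\Lambda_j=2^{j\nu}\Lambda$, $\delta_j=2^{-j}h$ and $\phi_Q(t)=f(t)_{Q,p}$. For almost every $t$ we write $f(t)=\sum_{j\geq0}f^j(t)$. Here $f^0(t)$ is the restriction of $f(t)$ to the cubes with $\phi_Q(t)\leq\Lambda_0$. For $j\geq1$, $f^j(t)$ is its restriction to the cubes with $\Lambda_{j-1}<\phi_Q(t)\leq\Lambda_j$. Define
\[
\Phi(x)=2\int_0^1\sum_{j\geq0}\mathcal M_{t,\delta_j}f^j(t)(x)\,dt.
\]

\emph{Absorption.}
Since $\vartheta<1$, the finiteness condition of Lemma~\ref{lem:freeze} holds for almost every $t$. We apply the lemma to $f^j(t)$ with $\delta=\delta_j$, sum over $j$ and integrate in $t$. As $|\beta_t|\leq f(t,X_t)$ and $[f^j(t)]\leq\Lambda_j$, we get
\[
\E\int_0^1|\beta_t|\,dt\leq\frac12\Phi(x)+C\eps^{d/p}\sum_{j\geq0}\Lambda_j\delta_j^{1-\vartheta}\;\E\int_0^1|\beta_t|\,dt.
\]
We have $\eps^{d/p}h^{1-\vartheta}=h^{1-H}$. So the factor in front of the last expectation equals $Cc_0\sum_j2^{-j(1-\vartheta-\nu)}$. By \eqref{nu} it is at most $1/2$ for small $c_0$. The expectation is finite, and we conclude that $\E\int_0^1|\beta_t|\,dt\leq\Phi(x)$.

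\emph{Proof of \eqref{Phi}.}
For $j=0$ we use \eqref{Mest} with $a=1$, which gives the contribution $C\|f\|_{1,1}$. For $j\geq1$ we use \eqref{Mest} with $a=p$. On the cubes selected by $f^j(t)$,
\[
2^{jHd/p}=2^{j\nu(q-1)}\leq C(\phi_Q(t)/\Lambda)^{q-1}.
\]
Moreover, $\Lambda^{1-q}=C\eps^{(q-1)/(\gamma-1)}$. Hence the terms with $j\geq1$ contribute at most
\[
C\eps^{(q-1)/(\gamma-1)}\int_0^1\eps^d\sum_Q\phi_Q(t)^q\,dt.
\]
If $q\leq p$, H\"older's inequality bounds the integral by $C_U\|f\|_{q,p}^q$, and $(q-1)/(\gamma-1)>1$ because $q>\gamma$. If $q>p$, the inclusion $\ell^p\subset\ell^q$ bounds the integral by $\eps^{d-dq/p}\|f\|_{q,p}^q$. The first inequality in \eqref{cond:3} says that $dq/p<(q-1)/(\gamma-1)$, so in this case the total exponent of $\eps$ exceeds $d\geq2$. Thus \eqref{Phi} holds with $1+\kappa=\min\{(q-1)/(\gamma-1),2\}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prp:cont}}\label{s:cont}
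We absorb the moderate part of the drift into the noise and apply Proposition~\ref{prp:stab} to the rest.

Let $m=\min(p,q)>\gamma$, and fix $a$ with $\gamma-1<a<m-1$. Put
\[
f_k=f\1_{\{f>2^k\}},\qquad\eps_k=2^{-ak}.
\]
Let $\Phi_k$ be given by Proposition~\ref{prp:stab} for $f_k$ and $\eps_k$. Since $\|f_k\|_{1,1}\leq2^{k(1-m)}\|f\|_{m,m}^m$, we have
\[
\eps_k^{-1}\int_{\R^d}\Phi_k\,dx\leq C\big(2^{-k(m-1-a)}+2^{-ka\kappa}\big).
\]
Consequently,
\begin{equation}\label{good}
\sum_k\big(\Phi_k(x)/\eps_k\big)^{1/2}<\infty
\end{equation}
for all $x$ outside a null set $\mathcal N$, which depends only on $f$.

Let $X$ be an $f$-process from $x\notin\mathcal N$. Write
\[
I_t=\int_0^t|\beta_s|^\gamma ds,\qquad I^k_t=\int_0^t|\beta_s|^\gamma\1_{\{|\beta_s|\leq2^k\}}\,ds,\qquad\tau_{k,L}=\inf\{t:I^k_t\geq L\}\wedge1.
\]
Each $I^k$ is continuous, and $I^k_t\uparrow I_t$ as $k\to\infty$. Let $\tilde\bP$ be the measure \eqref{gir} associated with the drift $\beta_t\1_{\{|\beta_t|\leq2^k,\ t<\tau_{k,L}\}}$, and let $\tilde B$ be the corresponding fractional Brownian motion. The process
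\[
x+\int_0^{t\wedge\tau_{k,L}}\beta_s\1_{\{|\beta_s|>2^k\}}\,ds+\tilde B_t
\]
agrees with $X$ up to $\tau_{k,L}$. Hence it is an $f_k$-process under $\tilde\bP$. By Proposition~\ref{prp:stab} and \eqref{gir2},
\[
\bP\Big(\int_0^{\tau_{k,L}}|\beta_s|\1_{\{|\beta_s|>2^k\}}\,ds\geq\eps_k\Big)\leq C_L\big(\Phi_k(x)/\eps_k\big)^{1/2}.
\]
We now use \eqref{good} and the Borel--Cantelli lemma. Almost surely, for every $L\in\mathbb N$ there is $k_0$ such that, for all $k\geq k_0$ and $t\in[0,1]$,
\begin{equation}\label{step}
I^k_t<L\quad\Longrightarrow\quad I^{k+1}_t\leq I^k_t+2^{(k+1)(\gamma-1)}\eps_k.
\end{equation}
The increments on the right are summable in $k$, because $a>\gamma-1$.

Fix a realization for which \eqref{step} holds, and suppose that $I_s<\infty$ for some $s<1$. Take an integer $L\geq I_s+2$. Increase $k_0$ so that the increments in \eqref{step} with $k\geq k_0$ sum to less than $1$. Since $I^{k_0}$ is continuous and $I^{k_0}_s\leq L-2$, there is $t>s$ with $I^{k_0}_t<L-1$. By induction, \eqref{step} gives $I^k_t<L$ for all $k\geq k_0$. Hence $I_t\leq L$.

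We have shown that $\{t:I_t<\infty\}$ is relatively open in $[0,1]$. The function $I$ is continuous on this set, and it is left-continuous everywhere by monotone convergence. It is therefore continuous with values in $[0,\infty]$.\qed

\appendix

\section{Building blocks}\label{s:A}

The two lemmas below are deterministic. Both use $d\geq2$.

\begin{lem}\label{lem:blob}
For $z\in\R^d$ there is a smooth divergence-free field $\Psi_z$, depending linearly on $z$, which equals $z$ on $\{|u|\leq1\}$ and is supported in $\{|u|<2\}$.
\end{lem}

\begin{proof}
Take $\zeta\in C_c^\infty(\{|u|<2\})$ equal to $1$ near the closed unit ball, and set
\[
(\Psi_z)_i(u)=\frac1{d-1}\sum_{j=1}^d\partial_j\big(\zeta(u)(z_iu_j-z_ju_i)\big).
\]
The divergence vanishes by antisymmetry. Near the closed unit ball, the sum equals $(d-1)z_i$.
\end{proof}

\begin{lem}\label{lem:net}
For every $\ell\in(0,1)$ there is a finite set $\mathcal P\subset\R^d\times\R^d$ such that
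\begin{enumerate}
\item $\dist(P,\mathcal P)\leq\ell(1+|P|^2)$ for all $P\in\R^d\times\R^d$;
\item $y+sz\neq y'+sz'$ for all $s\in[0,1]$ and all distinct $(y,z),(y',z')\in\mathcal P$.
\end{enumerate}
\end{lem}

\begin{proof}
Start from a finite $\ell/2$-dense subset of the closed ball of radius $1/\ell$ in $\R^{2d}$. Modify its points one after another, moving the component $y$ by less than $\ell/2$ and keeping $z$. At each step, the values of $y$ that violate (2) with an earlier point form a finite union of segments. This is a null set in $\R^d$, so it can be avoided. The resulting set satisfies $\dist(P,\mathcal P)\leq\ell+(|P|-1/\ell)_+\leq\ell+\ell|P|^2$.
\end{proof}

\begin{thebibliography}{BCDL}

\bibitem[BCDL]{BCDL} E. Bru\`e, M. Colombo, C. De Lellis, Positive solutions of transport equations and classical nonuniqueness of characteristic curves, \emph{Arch. Ration. Mech. Anal.} 240 (2021).

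\bibitem[BCK]{BCK} E. Bru\`e, M. Colombo, A. Kumar, Sharp nonuniqueness in the transport equation with Sobolev velocity field, arXiv:2405.01670.

\bibitem[BG]{BG} O. Butkovsky, S. Gallay, Weak existence for SDEs with singular drifts and fractional Brownian or L\'evy noises beyond the subcritical regime, arXiv:2311.12013.

\bibitem[CC]{CC} L. Caravenna, G. Crippa, A directional Lipschitz extension lemma, with applications to uniqueness and Lagrangianity for the continuity equation, \emph{Comm. Partial Differential Equations} 46 (2021).

\bibitem[CDZ]{CDZ} W. Chen, Z. Dong, X. Zhu, Sharp nonuniqueness of solutions to stochastic Navier--Stokes equations, \emph{SIAM J. Math. Anal.} 56 (2024).

\bibitem[DR]{DR} A. Debussche, M. Romito, Existence of densities for the 3D Navier--Stokes equations driven by Gaussian noise, \emph{Probab. Theory Related Fields} 158 (2014).

\bibitem[DU]{DU} L. Decreusefond, A. S. \"Ust\"unel, Stochastic analysis of the fractional Brownian motion, \emph{Potential Anal.} 10 (1999).

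\bibitem[FP]{FP} N. Fournier, J. Printems, Absolute continuity for some one-dimensional processes, \emph{Bernoulli} 16 (2010).

\bibitem[Gal]{Gal} L. Galeati, Almost-everywhere uniqueness of Lagrangian trajectories for 3D Navier--Stokes revisited, arXiv:2406.12788.

\bibitem[GG]{GG} L. Galeati, M. Gerencs\'er, Solution theory of fractional SDEs in complete subcritical regimes, \emph{Forum Math. Sigma} 13 (2025).

\bibitem[GP]{GP} L. Gr\"afner, N. Perkowski, Weak well-posedness of energy solutions to singular SDEs with supercritical distributional drift, preprint (2024).

\bibitem[HZ]{HZ} Z. Hao, X. Zhang, SDEs with supercritical distributional drifts, preprint (2023).

\bibitem[HR]{HR} E. Hess-Childs, K. Rowan, Sharp pathwise nonuniqueness for additive SDEs, arXiv:2604.23883.

\bibitem[HZZ]{HZZ} M. Hofmanov\'a, R. Zhu, X. Zhu, Non-uniqueness in law of stochastic 3D Navier--Stokes equations, \emph{J. Eur. Math. Soc.} 26 (2024).

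\bibitem[Kry1]{Kry} N. V. Krylov, On time inhomogeneous stochastic It\^o equations with drift in $L_{d+1}$, arXiv:2005.08831.

\bibitem[Kry2]{Kry2} N. V. Krylov, Stochastic It\^o equations and parabolic second-order equations with singular drift, arXiv:2605.03236.

\bibitem[KR]{KR} N. V. Krylov, M. R\"ockner, Strong solutions of stochastic equations with singular time dependent drift, \emph{Probab. Theory Related Fields} 131 (2005).

\bibitem[Kum]{Kum} A. Kumar, Nonuniqueness of trajectories on a set of full measure for Sobolev vector fields, arXiv:2301.05185.

\bibitem[Le]{Le} K. L\^e, A stochastic sewing lemma and applications, \emph{Electron. J. Probab.} 25 (2020).

\bibitem[Lu]{Lu} H. L\"u, Non-uniqueness for nonlinear Fokker--Planck equations and their associated distribution-dependent SDEs, arXiv:2606.31500.

\bibitem[LR]{LR} H. L\"u, M. R\"ockner, Sharp non-uniqueness in law for stochastic differential equations on the whole space, arXiv:2510.08248.

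\bibitem[LRZ]{LRZ} H. L\"u, M. R\"ockner, X. Zhu, Non-uniqueness of (stochastic) Lagrangian trajectories for Euler equations, arXiv:2504.16687.

\bibitem[LZ]{LZ} D. Luo, G. Zhao, Strong solvability and its failure for critical SDEs, arXiv:2610.41128.

\bibitem[MSa]{MSa} S. Modena, G. Sattig, Convex integration solutions to the transport equation with full dimensional concentration, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 37 (2020).

\bibitem[MSo]{MSo} T. Moerschell, M. Sorella, Non-uniqueness of parabolic solutions for advection-diffusion equation, arXiv:2410.03308.

\bibitem[NO]{NO} D. Nualart, Y. Ouknine, Regularization of differential equations by fractional noise, \emph{Stochastic Process. Appl.} 102 (2002).

\bibitem[Pit]{Pit} L. D. Pitt, Local times for Gaussian vector fields, \emph{Indiana Univ. Math. J.} 27 (1978).

\bibitem[RZ]{RZ} M. R\"ockner, G. Zhao, SDEs with critical time dependent drifts: weak solutions, \emph{Bernoulli} 29 (2023).

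\bibitem[Tre]{Tre} D. Trevisan, Well-posedness of multidimensional diffusion processes with weakly differentiable coefficients, \emph{Electron. J. Probab.} 21 (2016).

\bibitem[ZZ]{ZZ} X. Zhang, G. Zhao, Stochastic Lagrangian path for Leray's solutions of 3D Navier--Stokes equations, \emph{Comm. Math. Phys.} 381 (2021).

\bibitem[Zha]{Zha} G. Zhao, Stochastic Lagrangian flows for SDEs with rough coefficients, preprint (2019).

\end{thebibliography}

\end{document}
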